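\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bn}{\mathbf{n}}
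\newcommand{\sa}{\mathsf{a}}
\newcommand{\sg}{\mathsf{c}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Simples}{\mathbf{\Delta}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}

\title[Quantised function algebras are crystal groupoid algebras]
{The quantised function algebras of a compact semisimple Lie group are crystal groupoid algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a simply connected compact semisimple Lie group. Sims and Yuncken
identified the crystal limit $C(K_0)$ with the $C^*$-algebra of a groupoid built
from Kashiwara crystals. We prove that the same groupoid algebra is isomorphic to
$C(K_q)$ for every $0\le q<1$, answering a question of Matassa and Yuncken. The
isomorphisms respect both the left and the right action of the maximal torus, and
are implemented by a norm-analytic path of unitaries. The theorem holds for every
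quotient of $K$ by a closed Poisson--Lie subgroup. We also determine exactly when
the isomorphism for $K$ can be made to restrict to one for a given quotient.
\end{abstract}

\maketitle

\section{Introduction}

The continuous functions on a simply connected compact semisimple Lie group $K$
deform to a family of $C^*$-algebras $C(K_q)$, $0<q<1$. Matassa and Yuncken
\cite{MY} extended this family to $q=0$ and showed that $C(K_0)$ is a higher-rank
graph algebra. Sims and Yuncken \cite{SY} then constructed the \emph{crystal
groupoid} $\cG(K)$, from a shift action of the dominant weights on an inverse
limit of crystals, and proved that
\begin{equation}\label{eq:SY}
  C(K_0)\cong C^*(\cG(K)).
\end{equation}
They obtained the same result for each quotient $X=X^{I,L}$ of $K$ by a closed
Poisson--Lie subgroup, with a groupoid $\cG(X)$. These quotients include the flag
manifolds, their canonical torus bundles $Y^I$, and the non-simply connected forms
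of $K$.

These theorems describe only the limit. Whether $C(K_q)\cong C(K_0)$ for $q>0$ is
left open in \cite[Remark~1.7]{MY}, and a positive answer is anticipated in
\cite{Gi2}. The answer is known for $\SU(2)$ \cite{Wo}, for quantum spheres and
projective spaces \cite{HS}, and for $\SU(3)$ by work of Giselsson \cite{Gi2}.
Quantum flag manifolds have also been described by amplified graphs, see
\cite{DZ,RZ} and the references there; for Stiefel manifolds see \cite{BDS}, and
for earlier groupoid models see \cite{Sh}. For general $K$, the closest result is
Giselsson's theorem \cite{Gi1}, extending Nagy \cite{Na}, that the $C(K_q)$ with
$0<q<1$ are mutually isomorphic, equivariantly for the right action of the maximal
torus $T$.

We extend \eqref{eq:SY} to the whole range of $q$.

\begin{theorem*}[see Theorem~\ref{thm:main} and Corollary~\ref{cor:groupoid}]
For every $K$, every $X=X^{I,L}$ and every $0\le q<1$, there are
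$T\times T$-equivariant $*$-isomorphisms
\[
  C(K_q)\cong C^*(\cG(K))\quad\text{and}\quad C(X_q)\cong C^*(\cG(X)).
\]
More precisely, in Soibelman's representation we have $C(X_q)=U_qC(X_0)U_q^*$,
where $(U_q)_{0\le q<1}$ is a path of $T\times T$-invariant unitaries which is
real-analytic in norm and starts at $U_0=1$.
\end{theorem*}

The two-sided equivariance and the norm-analyticity go beyond \cite{Gi1} even
between positive values of $q$. The former yields twisted groupoid models for the
multiparameter deformations of $K$ (Corollary~\ref{cor:twisted}).

The theorem cannot extend to $q=1$, where the algebra is commutative. Nor can it
hold for polynomial functions, since those algebras determine $q$ \cite{Yu}. One
might still hope for a single isomorphism which works for $K$ and for its
quotients simultaneously. This fails in all but the trivial cases.

\begin{theorem*}[see Theorem~\ref{thm:inclusion}]
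Let $0<q<1$. There is a $*$-isomorphism $C(K_0)\to C(K_q)$ carrying
$C(X^{I,L}_0)$ onto $C(X^{I,L}_q)$ if and only if $I$ is a union of connected
components of the Dynkin diagram.
\end{theorem*}

As in \cite{Na,Gi1}, we construct the isomorphism by adding one Schubert cell at a
time, and our treatment of the boundary of a cell is modelled on that of Neshveyev
and Tuset \cite[\S3]{NT}. The new ingredient is that the unitaries which intertwine
Soibelman's representations are analytic in $q$ \emph{in operator norm}, up to and
including $q=0$. For reduced words, these unitaries are normalised transition
matrices between PBW bases \cite{KOY,Ta}, but we need no formulas for them. We
expand them over long words in a crystal and show that words with many changes of
letter contribute little. This idea is suggested by the kink states of the
$q$-deformed Heisenberg chain \cite{GW}. With analyticity in hand, the lifting
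lemma of \cite{Na,Gi1} can be replaced by Kato's parallel transport equation
\cite[II.4.2]{Ka}, and that equation can be averaged over $T$.

\medskip

Section~\ref{sec:reps} sets up Soibelman's representations for $0\le q<1$.
Section~\ref{sec:intertwiners} proves the analyticity of their intertwiners.
Section~\ref{sec:iso} contains the isomorphism theorem and its consequences, and
Section~\ref{sec:inclusion} treats the inclusions $C(X_q)\subseteq C(K_q)$.

\subsection*{Conventions and notation}

We take $0\in\NN$ and $0^0=1$. The coproduct and involution of
$\cU_q(\mathfrak g)$ are those of \cite{MY}, and $\cU_i$ is the copy of
$\cU_{q_i}(\mathfrak{sl}_2)$ attached to $i\in\Simples$, where
$q_i=q^{(\alpha_i,\alpha_i)/2}$. As in \cite{SY}, $\bP$ and $\bQ$ are the weight
and root lattices, $\cB(\lambda)$ is the crystal of $V(\lambda)$, and
$b_w(\lambda)$ is its extremal element of weight $w\lambda$. For
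$I\subseteq\Simples$, the lattice $\bP_I$ is spanned by the $\varpi_i$ with
$i\in I$, the group $W_I$ is generated by the $s_j$ with $j\notin I$, and $W^I$ is
the set of minimal representatives for $W/W_I$. The longest element of $W^I$ is
$w_0^I$. For a subgroup $L\le\bP_I$, we write $T_L\subseteq T$ for its annihilator.

A family of bounded operators is \emph{analytic} if it extends to a
norm-holomorphic function on a complex neighbourhood of $[0,1)$. We write
$x\equiv y$ if $x-y$ is compact.

\section{Soibelman's representations}
\label{sec:reps}

\subsection{Analytic bases}

Label the standard basis of the fundamental $\cU_q(\mathfrak{sl}_2)$-module $\CC^2$
by $0$ and $1$, with $0$ of highest weight. The basis of $(\CC^2)^{\otimes m}$ is
then labelled by words $\epsilon\in\{0,1\}^m$. Let $|\epsilon|$ be the number of
ones in $\epsilon$, and let $\iota(\epsilon)$ be the number of pairs of positions
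in which a $0$ precedes a $1$. The submodule $V(m)$ generated by $0^m$ has the
orthogonal basis $\sum_{|\epsilon|=k}q^{\iota(\epsilon)}\epsilon$, $0\le k\le m$.
These vectors remain analytic after normalisation.

Fix $\lambda\in\bP^+$. The Gram matrix $\Gamma(q)$ of Kashiwara's global basis
\cite{Kas} of $V(\lambda)$ is polynomial in $q$, with $\Gamma(0)=1$, and it is
positive definite for $0<q<1$. Applying $\Gamma(q)^{-1/2}$ to the global basis
gives an orthonormal basis $(\xi_b)_{b\in\cB(\lambda)}$ of weight vectors. We use
it to identify $V(\lambda)$ with $\ell^2(\cB(\lambda))$ for all $q$.

\begin{lemma}\label{lem:strings}
For each $i$, there are finitely many $\cU_i$-linear partial isometries
$\kappa:(\CC^2)^{\otimes m}\to V(\lambda)$, with $m$ depending on $\kappa$ and
with initial space $V(m)$, such that $\sum\kappa\kappa^*=1$, each $\kappa(0^m)$ is
a weight vector, and each matrix $\kappa(b,\epsilon)$ is real and analytic.
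\end{lemma}

\begin{proof}
In the global basis, the Kashiwara operators $\tilde E_i,\tilde F_i$ have real
rational entries whose nonzero poles are roots of unity. They preserve the crystal
lattice, so they have no pole at $0$. Hence $1-\tilde F_i\tilde E_i$, the
orthogonal projection onto $\ker E_i$, is analytic. Its range therefore has a real
analytic orthonormal frame of weight vectors \cite[II.4.2 and II.6.2]{Ka}.

Let $\eta$ belong to this frame and put $m=\langle\wt\eta,\alpha_i^\vee\rangle$.
For $k\le m$ we have $\tilde E_i^k\tilde F_i^k\eta=\eta$, so $\tilde F_i^k\eta$
does not vanish anywhere on $[0,1)$. Let $\kappa$ send the $k$th normalised basis
vector of $V(m)$ to $\tilde F_i^k\eta/\|\tilde F_i^k\eta\|$.
\end{proof}

Write $u_{b'b}=\langle\xi_{b'}|\cdot|\xi_b\rangle\in\cO(K_q)$ and
$f_b=u_{b,b_e(\lambda)}$. For words $c=c_1\cdots c_N$ and $c'=c'_1\cdots c'_N$ in
the alphabet $\cB(\lambda)$, put
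\[
  u_{c'c}=u_{c'_1c_1}\cdots u_{c'_Nc_N},\qquad f_c=f_{c_1}\cdots f_{c_N}.
\]
The $u_{c'c}$ are the matrix coefficients of $V(\lambda)^{\otimes N}$. By
Lemma~\ref{lem:strings},
\begin{equation}\label{eq:restriction}
  u_{b'b}|_{\cU_i}=\sum_\kappa\sum_{\epsilon',\epsilon}
  \kappa(b',\epsilon')\,\kappa(b,\epsilon)\,u_{\epsilon'\epsilon}.
\end{equation}

\subsection{The representations}

For $\SU_q(2)$ we have
\[
  \begin{pmatrix}u_{00}&u_{01}\\u_{10}&u_{11}\end{pmatrix}
  =\begin{pmatrix}\sa&-q\sg^*\\ \sg&\sa^*\end{pmatrix},
  \qquad \sa\sg=q\sg\sa,\quad \sa\sg^*=q\sg^*\sa,
\]
and the standard representation on $\ell^2(\NN)$ is
\[
  \pi^q(\sa)e_n=\sqrt{1-q^{2n}}\,e_{n-1},\qquad \pi^q(\sg)e_n=q^ne_n.
\]
These are analytic families in the Toeplitz algebra $\cT=C^*(S)$, where
$Se_n=e_{n+1}$. Let $\pi_i^q$ be the representation of $\cO(K_q)$ given by
restriction to $\cU_i$ followed by $\pi^{q_i}$.

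Write $\varrho\boxtimes\varrho'=(\varrho\otimes\varrho')\Delta$. For any word
$\bi=i_1\cdots i_\ell$ in $\Simples$, put
\[
  \pi_\bi^q=\pi^q_{i_1}\boxtimes\cdots\boxtimes\pi^q_{i_\ell}
  \quad\text{on}\quad H_\bi=\ell^2(\NN^\ell).
\]
By \eqref{eq:restriction}, $\pi^q_\bi(u_{b'b})$ is an analytic family in
$\cT^{\otimes\ell}$, and we denote its value at $q=0$ by $\pi^0_\bi(u_{b'b})$. We
fix a reduced word for each $w\in W$, and write $\pi^q_w$ and $H_w$ accordingly.
Soibelman \cite{So} proved that, for $0<q<1$, different reduced words for $w$ give
equivalent representations.

A \emph{torus representation} is a unitary representation $\theta$ of $\bP$ on a
Hilbert space $\cM$, independent of $q$. It defines a representation of $C(T)$,
and hence one of $\cO(K_q)$, with $u_{b'b}\mapsto\delta_{b'b}\theta(\wt b)$. Let
$\chi$ be the torus representation by multiplication on $L^2(T)$, and put
$\Pi^q_w=\pi_w^q\boxtimes\chi$. We view $\Pi^q_w$ as taking values in the
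norm-continuous functions $C(T,B(H_w))$.

For a reduced word $\bi$ of $w$, give $e_\bn$ the \emph{degree}
\[
  \sum_k n_k\,s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}\in\bQ^+.
\]
The \emph{vacuum} $e_0$ is the only basis vector of degree $0$. By
\eqref{eq:restriction}, the operator $\pi_i^q(u_{b'b})$ vanishes unless
$\wt b-\wt b'\in\ZZ\alpha_i$, and it sends $e_n$ to a multiple of $e_{n+k}$, where
$k\alpha_i=s_i\wt b-\wt b'$. Telescoping, we find that
\begin{equation}\label{eq:degree}
  \pi^q_\bi(u_{b'b})\ \text{ has degree }\ w\wt b-\wt b'.
\end{equation}
For $s\in T$, let $D_s$ multiply vectors of degree $\nu$ by $s^\nu$. Then
$T\times T$ acts on $C(T,B(H_w))$ by
\begin{equation}\label{eq:action}
  ((s,t)\cdot F)(t')=D_s^*\,F\big(t'\,t\,w^{-1}(s)\big)\,D_s.
\end{equation}
This action does not depend on $q$. By \eqref{eq:degree}, $\Pi^q_w(u_{b'b})$ has
bidegree $(\wt b',\wt b)$, so \eqref{eq:action} implements left and right
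translation. We abbreviate $(1,t)\cdot F$ to $t\cdot F$.

\subsection{The function algebras}

To treat all $q$ together, let $\cF_I$ be the free unital $*$-algebra on the
symbols $f_b$, for $b\in\cB(\lambda)$ and $\lambda\in\bP_I^+$. Each $\pi^q_\bi$
and $\Pi^q_w$, $0\le q<1$, is a representation of $\cF_I$. Then
\begin{equation}\label{eq:algebras}
  C(Y^I_q)=\overline{\Pi^q_{w_0}(\cF_I)},\qquad
  C(X^{I,L}_q)=C(Y_q^I)^{T_L},\qquad C(K_q)=C(Y^{\Simples}_q),
\end{equation}
where $T_L$ acts on the right. For $q>0$, this holds because $\Pi^q_{w_0}$ is
faithful on $C(K_q)$ and $\cO(X_q^{I,L})$ is spanned by the products $f_a^*f_b$
with $a\in\cB(\mu)$, $b\in\cB(\lambda)$, $\mu,\lambda\in\bP_I^+$ and
$\lambda-\mu\in L$; see \cite[Corollary~2.4 and Theorem~3.1]{NT}, which build on
\cite{So,St}. For $q=0$, it is the definition in \cite{MY,SY}. Our basis gives the
same limits as the one used there, because $\Gamma(0)=1$.

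If $j\notin I$ and $\lambda\in\bP_I^+$, then $\cU_j$ acts trivially on the highest
weight vector of $V(\lambda)$. So, for any word $\bj$ in $\Simples\setminus I$,
\begin{equation}\label{eq:parabolic}
  \pi^q_{\bi\bj}(a)=\pi^q_\bi(a)\otimes1,\qquad a\in\cF_I.
\end{equation}

\subsection{The vacuum vector}

Let $p_0$ be the projection onto $\CC e_0$.

\begin{lemma}\label{lem:vacuum}
Let $\bi$ be a reduced word for $w$, let $\lambda\in\bP^+$, and let $0\le q<1$.
\begin{enumerate}
\item[(a)] For $b\in\cB(\lambda)$, we have $\pi^q_\bi(f_b)=0$ unless
$\wt b\in w\lambda+\bQ^+$.
\item[(b)] With
$m_k=\langle s_{i_{k+1}}\cdots s_{i_\ell}\lambda,\alpha_{i_k}^\vee\rangle$, we have
\[
  \pi^q_\bi(f_{b_w(\lambda)})e_\bn=\prod_kq_{i_k}^{m_kn_k}\,e_\bn .
\]
\item[(c)] If $\lambda=\sum_{i\in I}\varpi_i$ and $w\in W^I$, then every
$m_k\geq1$, and
\[
  Q_N:=\sum_{c\in\cB(\lambda)^N}\pi_\bi^q(f_c)^*\,p_0\,\pi_\bi^q(f_c)
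  \longrightarrow1\quad\text{strongly}.
\]
In particular, the vectors $\pi^q_\bi(f_c)^*e_0$ span a dense subspace.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) are due to Soibelman for $q>0$, and they pass to $q=0$ by
continuity. For (a), see \cite[Lemma~2.3(ii)]{NT}. For (b), write $\bi=i_1\bj$ and
$w=s_{i_1}w'$, and expand
\[
  \pi_\bi(f_{b_w})=\sum_b\pi_{i_1}(u_{b_w,b})\otimes\pi_\bj(f_b).
\]
By (a), a nonzero term has $\wt b\in w'\lambda+\NN\alpha_{i_1}$, which forces
$b=b_{w'}$. Since $u_{b_w,b_{w'}}$ restricts to $\sg^{m_1}$, induction gives (b).

For (c), the positive root $s_{i_\ell}\cdots s_{i_{k+1}}\alpha_{i_k}$ is made
negative by $w\in W^I$. It is therefore not in the span of $\Simples\setminus I$,
and so $m_k\ge1$. Since $\sum_bf_b^*f_b=1$, the operator $1-Q_N$ is a positive
contraction, and
\[
  \langle e_\bn,(1-Q_N)e_\bn\rangle=\sum_c\|(1-p_0)\pi^q_\bi(f_c)e_\bn\|^2.
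\]
Let $h$ be the height of the degree of $e_\bn$. By (a) and \eqref{eq:degree}, each
$f_b$ with $b\ne b_w$ strictly lowers the height. By (b), $f_{b_w}$ preserves the
height and has norm at most $q$ on $e_0^\perp$. So in a nonzero term, $c$ has at
most $h$ letters other than $b_w$, and the term is at most $q^{2(N-h)}$. There are
$O(N^h)$ such words. Hence the sum tends to $0$, which proves (c).
\end{proof}

\section{Analyticity of the intertwiners}
\label{sec:intertwiners}

\subsection{An estimate for long words}

Fix $\lambda\in\bP^+$ and $r_0<1$. Choose a convex complex neighbourhood $\Omega$
of $[0,r_0]$, contained in a disc $|q|\le r<1$, on which the finitely many
functions $\kappa(b,\epsilon)$ are holomorphic and bounded. For words
$c,c'\in\cB(\lambda)^N$, the functions
\[
  A_\bi(c',\bn';c,\bn)=\langle e_{\bn'},\pi^q_\bi(u_{c'c})e_\bn\rangle
\]
are real for $0\le q\le r_0$ and extend holomorphically to $\Omega$. Algebraic
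identities between them persist on $\Omega$.

Call a word \emph{elementary} if it is a single letter or a power of an extremal
letter. Let $d(c)$ be the least number of elementary words whose concatenation is
$c$. Clearly $d(cc')\le d(c)+d(c')$. For the alphabet $\{0,1\}$, $d(\epsilon)$ is
the number of maximal constant runs of $\epsilon$.

\begin{proposition}\label{prop:estimate}
Let $\bi$ be any word in $\Simples$. For every $C\ge1$ there is $C'\ge1$ such
that, for all $N\geq1$, all $q\in\Omega$ and all values of the free indices,
\begin{align}
  \sum_{c',\bn'}C^{d(c')}\,|A_\bi(c',\bn';c,\bn)|&\le (C')^{d(c)},\label{eq:col}\\
  \sum_{c,\bn}C^{d(c)}\,|A_\bi(c',\bn';c,\bn)|&\le (C')^{d(c')}.\label{eq:row}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: constant words for $\SU(2)$.} Let $\epsilon\in\{0,1\}^M$, and put
$k=|\epsilon|$ and $\iota=\iota(\epsilon)$. The commutation relations give the
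first column of the following table.
\[
\begin{array}{l|l|l}
 & \text{fixed index} & p(k)\\ \hline
u_{\epsilon,0^M}=q^\iota\,\sg^k\sa^{M-k} & n & k(n-M+k)\\
u_{\epsilon,1^M}=q^\iota\,\sa^{*k}(-q\sg^*)^{M-k} & n & (M-k)(n+1)\\
u_{0^M,\epsilon}=q^\iota\,(-q\sg^*)^k\sa^{M-k} & n' & k(n'+1)\\
u_{1^M,\epsilon}=q^\iota\,\sa^{*k}\sg^{M-k} & n' & (M-k)(n'-k)
\end{array}
\]
Each of these acts as a weighted shift $e_n\mapsto e_{n'}$. Once the indicated
index is fixed, there is at most one nonzero matrix entry. It equals
$\pm q^{\iota+p(k)}$ times a product of factors $\sqrt{1-q^{2j}}$ with distinct
$j\geq1$, and that product has modulus at most $\prod_j(1+r^{2j})$.

The entry vanishes unless $k\ge M-n$ in the first line, and unless $k\le n'$ in the
last. In every line, list the admissible values of $k$ starting from the end where
$p=0$. The $j$th value then has $p\ge j$, so $\sum_kr^{p(k)}\le(1-r)^{-1}$.

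For fixed $k$, the word $\epsilon$ is determined by the partition of
$\iota(\epsilon)$ which records the number of zeros preceding each one. If that
partition has $g$ distinct nonzero parts, then $d(\epsilon)\le2g+2$. Hence
\[
  \sum_{|\epsilon|=k}C^{d(\epsilon)}r^{\iota(\epsilon)}
  \le C^2\prod_{j\ge1}\Big(1+\frac{C^2r^j}{1-r^j}\Big)<\infty .
\]
Thus, for $\SU(2)$, the left sides of \eqref{eq:col} and \eqref{eq:row} are bounded
uniformly in $M$ when the fixed word is $0^M$ or $1^M$.

\emph{Step 2: elementary words, with $\bi=i$.} For a single letter, both sums are
bounded by \eqref{eq:restriction}. Now take $b^N$ with $b$ extremal. Extremal
weights have multiplicity one and lie at the ends of their $\alpha_i$-strings. So
$\xi_b=\pm\kappa(\delta^m)$ for some $\kappa$ from Lemma~\ref{lem:strings} and
some $\delta\in\{0,1\}$, and both $\kappa(0^m)$ and $\kappa(1^m)$ are extremal
basis vectors up to sign.

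If $m=0$, there is nothing to prove. Otherwise, on $\cU_i$ we have
\[
  u_{c,b^N}=\pm\sum_\epsilon\kappa^{\otimes N}(c,\epsilon)\,u_{\epsilon,\delta^{mN}},
  \qquad
  u_{b^N,c}=\pm\sum_\epsilon\kappa^{\otimes N}(c,\epsilon)\,u_{\delta^{mN},\epsilon},
\]
with $\epsilon\in\{0,1\}^{mN}$. Cut $\epsilon$ into $N$ blocks of length $m$. Fewer
than $d(\epsilon)$ blocks are nonconstant. The remaining blocks form at most
$d(\epsilon)$ runs of equal blocks, and each such run is sent, up to sign, to a
power of an extremal letter. If $C_0\ge1$ bounds the absolute column sums of
$\kappa$ on $\Omega$, it follows that
\[
  \sum_cC^{d(c)}|\kappa^{\otimes N}(c,\epsilon)|\le(C_0C^2)^{d(\epsilon)}.
\]
Step 1, applied with $C_0C^2$ in place of $C$ and $q_i$ in place of $q$, now bounds
both sums by a constant $C'$ independent of $N$.

\emph{Step 3: arbitrary words, with $\bi=i$.} Factor the fixed word into the least
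possible number $d$ of elementary words, and cut the summation word at the same
places. Then $u_{c'c}$ is a product of $d$ factors. Use the subadditivity of
$d(\cdot)$ and apply Step 2 to one factor at a time, from right to left for
\eqref{eq:col} and from left to right for \eqref{eq:row}. This gives the bound
$(C')^d$.

\emph{Step 4: arbitrary $\bi$.} The coproduct formula gives
\[
  A_{i\bj}(c',n'\bn';c,n\bn)=\sum_{c''}A_i(c',n';c'',n)\,A_\bj(c'',\bn';c,\bn).
\]
For \eqref{eq:col}, apply the estimate for $i$, and then the estimate for $\bj$
with the resulting $C'$ in place of $C$. For \eqref{eq:row}, reverse the order.
Induction on the length of $\bi$ finishes the proof.
\end{proof}

\subsection{Intertwiners}

The estimate shows that an intertwiner is analytic as soon as it behaves well on
the vacuum.

\begin{lemma}\label{lem:criterion}
Let $\bi$ be a reduced word and $\bj$ any word. Let $\theta$ be a torus
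representation which permutes an orthonormal basis of $\cM$. For $0<q<1$, let
$Z_q:H_\bi\otimes\cM\to H_\bj$ be a unitary intertwining
$\pi^q_\bi\boxtimes\theta$ with $\pi^q_\bj$. Suppose that the matrix entries of
$Z^\circ_q=Z_q(p_0\otimes1)$ extend holomorphically to the unit disc, with
absolute row and column sums bounded uniformly on compact subsets. Then $Z_q$
extends to an analytic family of unitaries on $[0,1)$.
\end{lemma}

\begin{proof}
Take $\lambda=\sum_{i\in\Simples}\varpi_i$ and $\Omega$ as above. For $q\in\Omega$,
put
\[
  Z_q^{(N)}=\sum_{c\in\cB(\lambda)^N}\pi^q_\bj(f_c)^{\mathsf T}\,Z_q^\circ\,
  (\pi^q_\bi\boxtimes\theta)(f_c),
\]
where $\mathsf T$ denotes the transpose. The matrix entries are finite sums of
holomorphic functions. For real $q\in(0,r_0]$ the transpose is the adjoint, so
$Z^{(N)}_q=Z_q(Q_N\otimes1)$. This converges strongly to $Z_q$ by
Lemma~\ref{lem:vacuum}(c).

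Let $M_c$ and $M'_c$ be the entrywise absolute values of
$(\pi^q_\bi\boxtimes\theta)(f_c)$ and $\pi^q_\bj(f_c)$. Recall that
$f_c=u_{c,b_e^N}$ and $d(b_e^N)=1$. By \eqref{eq:row}, there is $C_1$ such that the
row sums of $M_c$ and $M'_c$ are at most $C_1^{d(c)}$. By \eqref{eq:col} with
$C=C_1$, there is $C_2$ which bounds the column sums of
\[
  \sum_cC_1^{d(c)}M_c\quad\text{and}\quad\sum_cC_1^{d(c)}M'_c .
\]
Let $C_3$ bound the absolute row and column sums of $Z_q^\circ$ on $\Omega$. Then
all absolute row and column sums of $Z^{(N)}_q$ are at most $C_2C_3$. By the Schur
test, $\|Z^{(N)}_q\|\le C_2C_3$ for all $N$ and all $q\in\Omega$.

By Vitali's theorem, the entries of $Z^{(N)}_q$ converge locally uniformly on
$\Omega$. The limit is a bounded operator-valued function with holomorphic
entries, so it is norm-holomorphic. It agrees with $Z_q$ on $(0,r_0]$, and is
therefore unitary at $0$ as well. Finally, $r_0<1$ was arbitrary.
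\end{proof}

For two families of representations of $\cO(K_q)$, $0<q<1$, write
$\varrho\approx\varrho'$ if they are intertwined by an analytic family of
unitaries. This equivalence relation is compatible with $\boxtimes$. For the
families considered here, the intertwining relation on $\cF_\Simples$ extends to
$q=0$ by continuity. Let $z$ be the bilateral shift on $\ell^2(\ZZ)$, and let
$\theta_i$ be the torus representation
$\mu\mapsto z^{\langle\mu,\alpha_i^\vee\rangle}$.

\begin{proposition}\label{prop:moves}
\leavevmode
\begin{enumerate}
\item[(a)] If $\bi$ and $\bj$ are reduced words for the same element, then
$\pi_\bi\approx\pi_\bj$, via degree-preserving unitaries.
\item[(b)] $\pi_i\boxtimes\pi_i\approx\pi_i\boxtimes\theta_i$.
\item[(c)] $\theta\boxtimes\pi_i\approx\pi_i\boxtimes(\theta\circ s_i)$ for every
torus representation $\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
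(a) For $q>0$, Soibelman's theorem gives a unitary intertwiner. It preserves
$\CC e_0$ by Lemma~\ref{lem:vacuum}(b) and (c), so we may assume that it fixes
$e_0$. Apply Lemma~\ref{lem:criterion} with $\cM=\CC$. Each $Z^{(N)}_q$ preserves
degrees by \eqref{eq:degree}, and hence so does the limit.

(b) It suffices to treat $\SU(2)$. For fixed $q>0$ the equivalence is classical,
see \cite{Ko}, but we need its form on the vacuum. Under $\pi\boxtimes\pi$, the
generators act by
\[
  \hat\sa=\sa\otimes\sa-q\,\sg^*\otimes\sg,\qquad
  \hat\sg=\sg\otimes\sa+\sa^*\otimes\sg .
\]
We first check that $\hat\sg$ is injective. If $\hat\sg\eta=0$, then
\[
  q^m\sqrt{1-q^{2n+2}}\;\eta_{m,n+1}+q^n\sqrt{1-q^{2m}}\;\eta_{m-1,n}=0
  \qquad(m,n\ge0).
\]
Induction from $m=0$ gives $\eta_{m,n}=0$ for $n>m$. On each remaining diagonal the
modulus of $\eta$ is nondecreasing, so $\eta=0$.

By the representation theory of $\SU_q(2)$ \cite{Wo}, it follows that $\hat\sg$
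restricts to a unitary $\hat z$ on $\ker\hat\sa$, and that
\[
  Z_q(e_n\otimes\eta)=(q^2;q^2)_n^{-1/2}\,\hat\sa^{*n}\hat z^n\eta,
  \qquad\eta\in\ker\hat\sa,
\]
is a unitary which intertwines $(\sa\otimes\hat z,\sg\otimes\hat z)$ with
$(\hat\sa,\hat\sg)$. Here $(x;x)_n=\prod_{j=1}^n(1-x^j)$.

Solving $\hat\sa\eta=0$ on each diagonal shows that $\ker\hat\sa$ has the
orthogonal basis
\[
  \eta_k=(q^2;q^2)_\infty^{1/2}\sum_{m-n=k}
  \frac{q^{mn}}{\sqrt{(q^2;q^2)_m(q^2;q^2)_n}}\;e_m\otimes e_n,\qquad k\in\ZZ.
\]
These are unit vectors, by the Durfee rectangle identity
\[
  \sum_{m-n=k}\frac{x^{mn}}{(x;x)_m(x;x)_n}=\frac1{(x;x)_\infty}.
\]
The operator $\hat\sg$ has nonnegative entries and raises $m-n$ by one, so
$\hat z\eta_k=\eta_{k+1}$. We may thus identify $(\ker\hat\sa,\hat z)$ with
$(\ell^2(\ZZ),z)$.

The nonzero columns of $Z^\circ_q$ are now the $\eta_k$. Their entries are
holomorphic in the unit disc, and are $O(r^{mn})$ uniformly for $|q|\le r<1$. Each
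row has one nonzero entry. So Lemma~\ref{lem:criterion} applies.

(c) Conjugate by the constant unitary
$\sum_n\theta(n\alpha_i)\otimes|e_n\rangle\langle e_n|$. By \eqref{eq:degree}, this
sends $\theta(\wt b')\otimes\pi_i(u_{b'b})$ to
$\theta(s_i\wt b)\otimes\pi_i(u_{b'b})$. Now flip the two legs.
\end{proof}

\subsection{Reduction of words}

The \emph{Demazure product} of a word is obtained by starting at $e\in W$ and, for
each letter $i$ in turn, replacing $v$ by the longer of $v$ and $vs_i$. In
particular, it is the product of a subword.

\begin{corollary}\label{cor:reduction}
Let $\bi,\bj$ be words and let $\theta$ be a torus representation. Then
$\pi_\bi\boxtimes\theta\boxtimes\pi_\bj\approx\pi_v\boxtimes\theta'$, where $v$ is
the Demazure product of $\bi\bj$ and $\theta'$ is a torus representation.
\end{corollary}

\begin{proof}
Use Proposition~\ref{prop:moves}(c) to move torus representations to the right, and
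absorb one letter at a time. If $vs_i>v$, then
$\pi_v\boxtimes\pi_i\approx\pi_{vs_i}$ by part (a). If $vs_i<v$, then parts (a) and
(b) give
\[
  \pi_v\boxtimes\pi_i\approx\pi_{vs_i}\boxtimes\pi_i\boxtimes\pi_i
  \approx\pi_{vs_i}\boxtimes\pi_i\boxtimes\theta_i
  \approx\pi_v\boxtimes\theta_i.\qedhere
\]
\end{proof}

\section{The isomorphism theorem}
\label{sec:iso}

Fix $I\subseteq\Simples$, and put $\lambda=\sum_{i\in I}\varpi_i$. Let
$T^I=\widehat{\bP_I}$, a quotient of $T$. On $\cF_I$, the representation $\Pi^q_w$
takes values in $C(T^I,B(H_w))$.

List $W^I$ as $w_1=e,w_2,\dots$ in nondecreasing order of the height of
$\lambda-w\lambda$. This refines the Bruhat order, and the list ends with $w_0^I$.
For $0\le q<1$, define
\[
  \mathcal A^m_q=\overline{\{(\Pi^q_{w_1}(a),\dots,\Pi^q_{w_m}(a))\mid a\in\cF_I\}}
  \ \subseteq\ \bigoplus_{k\le m}C(T^I,B(H_{w_k})).
\]
The action \eqref{eq:action} restricts to a point-norm continuous action on
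$\mathcal A^m_q$. Note that $\mathcal A^1_q=C(T^I)$ for all $q$.

\subsection{The boundary of a cell}

\begin{lemma}\label{lem:boundary}
Let $e\ne w\in W^I$. There are finitely many $v_j<w$ in $W^I$, torus
representations $(\vartheta_j,\cM_j)$, and an analytic family of isometries
$V_q:H_w\to\bigoplus_jH_{v_j}\otimes\cM_j$ such that
\[
  V_q\,\pi^q_w(a)\equiv\varrho^q(a)\,V_q,\qquad\text{where }
  \varrho^q=\bigoplus_j\pi^q_{v_j}\boxtimes\vartheta_j,
\]
for all $a\in\cF_I$ and all $0\le q<1$.
\end{lemma}

\begin{proof}
Let $i_1\cdots i_\ell$ be the chosen word for $w$. Let $\sigma_j$ be the
representation of $\cT^{\otimes\ell}$ on
$\ell^2(\NN^{j-1}\times\ZZ\times\NN^{\ell-j})$ obtained by applying the symbol map
$S\mapsto z$ in the $j$th leg. Define $V^{(j)}$ from $\ell^2(\NN^\ell)$ to this
space by
\[
  V^{(j)}e_\bn=h_j(\bn)e_\bn,\qquad
  h_j(\bn)=\Big(\frac{n_j+1}{\sum_k(n_k+1)}\Big)^{1/2}.
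\]
As $\bn\to\infty$, the change in $h_j$ under a unit step tends to $0$, and $h_j$
itself tends to $0$ along the face $n_j=0$. Hence $V^{(j)}x\equiv\sigma_j(x)V^{(j)}$
when $x$ is $S$ or $S^*$ in any one leg, and therefore for all
$x\in\cT^{\otimes\ell}$. Since $\sum_jh_j^2=1$, the column $V=(V^{(j)})_j$ is an
isometry.

The symbol of $\pi^q_i$ is the torus representation $\mu\mapsto\theta_i(-\mu)$.
So Corollary~\ref{cor:reduction} gives
$\sigma_j\circ\pi_w\approx\pi_v\boxtimes\theta'$, where $v$ is the product of a
proper subword of $i_1\cdots i_\ell$. In particular $v<w$. Let $v_j\in W^I$
represent $vW_I$, so that $v_j\le v<w$. By Proposition~\ref{prop:moves}(a) and
\eqref{eq:parabolic}, on $\cF_I$ the family $\pi_v\boxtimes\theta'$ is analytically
equivalent to $\pi_{v_j}\boxtimes\vartheta_j$, where $\vartheta_j$ is a multiple of
$\theta'$. Composing $V$ with the direct sum of these analytic unitaries gives
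$V_q$.
\end{proof}

Now let $w=w_m$ with $m\geq2$. The representation $\varrho^q$ extends to
$\mathcal A^{m-1}_q$: its $j$th summand is $\id\otimes\vartheta_j$ applied to the
coordinate $v_j$. Define a linear contraction
\[
  \Psi_q:\mathcal A_q^{m-1}\to C(T^I,B(H_w)),\qquad
  \Psi_q(x)(t)=V_q^*\,\varrho^q(t\cdot x)\,V_q .
\]

\begin{lemma}\label{lem:extension}
For $0\le q<1$,
\[
  \mathcal A^m_q=\{(x,\Psi_q(x)+F)\mid x\in\mathcal A^{m-1}_q,\ F\in C(T^I,\cK(H_w))\}.
\]
\end{lemma}

\begin{proof}
The right side is closed, and it contains the image of $\cF_I$ by
Lemma~\ref{lem:boundary}. Since $\mathcal A^m_q\to\mathcal A^{m-1}_q$ is
surjective, it remains to show that $\mathcal A^m_q$ contains
$0\oplus C(T^I,\cK(H_w))$.

Put $f=f_{b_w(\lambda)}$. For $k<m$ we have $w\lambda\notin w_k\lambda+\bQ^+$, so
$\Pi^q_{w_k}(f)=0$ by Lemma~\ref{lem:vacuum}(a). By parts (b) and (c) of that
lemma, $1$ is isolated in the spectrum of $\Pi^q_w(f^*f)$, with spectral projection
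$p_0\otimes1$. Thus $(0,p_0\otimes1)\in\mathcal A^m_q$.

Multiplying by $f_{b_w(\mu)}$ gives $(0,p_0\otimes\chi(\mu))$ for every
$\mu\in\bP_I^+$, and these elements generate $0\oplus(p_0\otimes C(T^I))$. Finally,
multiply on the left by the $f_c^*$ and on the right by the $f_{c'}$, and use the
density statement in Lemma~\ref{lem:vacuum}(c).
\end{proof}

\subsection{Proof of the isomorphism}

\begin{proposition}\label{prop:induction}
There are analytic families of degree-preserving unitaries $U_w(q)$ on $H_w$, for
$w\in W^I$, such that $U_w(0)=1$ and, for every $m$ and $q$,
\[
  \phi^m_q=\Ad\Big(\bigoplus_{k\le m}U_{w_k}(q)\Big)
  \quad\text{maps }\mathcal A^m_0\text{ onto }\mathcal A^m_q .
\]
\end{proposition}

\begin{proof}
Take $U_e=1$. Let $w=w_m$, and suppose that $\phi_q=\phi_q^{m-1}$ has been
constructed. It commutes with the action \eqref{eq:action}, because degree-preserving
constant functions are invariant. Put
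\[
  \tilde U_q=\bigoplus_jU_{v_j}(q)\otimes1,\qquad J_q=\tilde U_q^*V_q .
\]
The $J_q$ form an analytic family of isometries. For $x\in\mathcal A^{m-1}_0$ we
have $\varrho^q(\phi_qx)=\tilde U_q\varrho^0(x)\tilde U_q^*$, and so
\[
  \psi_q(x):=\Psi_q(\phi_qx)(1)=J_q^*\varrho^0(x)J_q
\]
is analytic in $q$.

By Lemma~\ref{lem:boundary}, $V_qV_q^*$ commutes with
$\varrho^q(\mathcal A^{m-1}_q)$ modulo compacts. Hence
\[
  \varrho^0(x)J_q\equiv J_q\psi_q(x),\qquad J_q^*\varrho^0(x)\equiv\psi_q(x)J_q^*.
\]
Write a dot for $d/dq$, and put $\Xi_q=\dot J_q^*J_q=-J_q^*\dot J_q$. This is an
analytic family of skew-adjoint operators, and
\begin{equation}\label{eq:flow}
  \dot\psi_q(x)=\dot J_q^*\varrho^0(x)J_q+J_q^*\varrho^0(x)\dot J_q
  \equiv[\Xi_q,\psi_q(x)].
\end{equation}

Next we average. For $y\in B(H_w)$ and $\nu\in\bP$, let
\[
  y^{(\nu)}=\int_Ts^{-\nu}D_syD_s^*\,ds
\]
be its part of degree $\nu$, the integral being taken weakly. The map
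$y\mapsto y^{(\nu)}$ is a linear contraction which preserves the compact operators.

Suppose that $x$ has bidegree $(\mu',\mu)$, and put $\nu=w\mu-\mu'$. Then $\phi_qx$
has the same bidegree. By averaging over $T\times T$, it lifts to an element
$(\phi_qx,F)\in\mathcal A^m_q$ of that bidegree. The operator $F(1)$ has degree
$\nu$ by \eqref{eq:action}, and $F(1)\equiv\psi_q(x)$ by
Lemma~\ref{lem:extension}. So the analytic family $y_q=\psi_q(x)^{(\nu)}$ satisfies
$y_q\equiv\psi_q(x)$ for all $q$.

Norm derivatives of compact families are compact, so \eqref{eq:flow} gives
$\dot y_q\equiv[\Xi_q,y_q]$. Taking parts of degree $\nu$, we get
\[
  \dot y_q\equiv[\Xi_q^{(0)},y_q].
\]
Let $U_w(q)$ be the solution of the linear equation
\[
  \dot U_w(q)=\Xi^{(0)}_q\,U_w(q),\qquad U_w(0)=1.
\]
It is analytic, unitary and degree-preserving, and it does not depend on $x$. The
derivative of $U_w(q)^*y_qU_w(q)$ is compact, so
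\[
  \psi_q(x)\equiv U_w(q)\,\psi_0(x)\,U_w(q)^*.
\]
By linearity and continuity, this holds for all $x\in\mathcal A^{m-1}_0$. Applying
it to $t\cdot x$ for every $t$ gives
\[
  \Psi_q(\phi_qx)-U_w(q)\Psi_0(x)U_w(q)^*\in C(T^I,\cK(H_w)).
\]
By Lemma~\ref{lem:extension}, $\phi^m_q$ maps $\mathcal A^m_0$ onto
$\mathcal A^m_q$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $I\subseteq\Simples$. There is an analytic family of degree-preserving
unitaries $U_q$ on $H_{w_0}$, with $U_0=1$, such that $\Phi_q=\Ad(U_q\otimes1)$ is a
$T\times T$-equivariant $*$-isomorphism
\[
  \Phi_q:C(X^{I,L}_0)\longrightarrow C(X^{I,L}_q)
\]
for every $L\le\bP_I$ and every $0\le q<1$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:moves}(a), the statement does not depend on the reduced
word for $w_0$. Choose the word for $w_0^I$ followed by a word in
$\Simples\setminus I$. By \eqref{eq:algebras} and \eqref{eq:parabolic}, $C(Y^I_q)$
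is then the image of $\mathcal A^{|W^I|}_q$ in its last coordinate, tensored with an
identity operator. So $U_q=U_{w_0^I}(q)\otimes1$ conjugates $C(Y^I_0)$ onto
$C(Y_q^I)$. It is invariant under \eqref{eq:action}, so $\Phi_q$ is equivariant and
restricts to the $T_L$-fixed points.
\end{proof}

\subsection{Groupoid models}

We recall what we need from \cite{SY}. The groupoid $\cG(X^{I,L})$ is amenable and
has a basis of compact open bisections
\[
  Z(a,b)=\{(xa,\mu-\nu,xb)\},\qquad a\in\cB(\mu),\ b\in\cB(\nu),
\]
where $\mu,\nu\in\bP_I^+$, $\mu-\nu\in L$, and $x$ ranges over the semi-infinite
crystal elements for which $xa$ and $xb$ are defined. By
\cite[Theorems~3.3 and~5.5]{SY}, the assignment
$f_a^*f_b\mapsto\mathbf 1_{Z(a,b)}$ identifies $\cO(X_0^{I,L})$ with the Steinberg
algebra of this groupoid, and identifies $C(X^{I,L}_0)$ with its $C^*$-algebra.

For general $I$ and $L$, the details of the last step are omitted in \cite{SY}, so
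we note the argument. The inverse of the algebraic isomorphism extends to a
gauge-equivariant surjection $C^*(\cG(X^{I,L}))\to C(X_0^{I,L})$. The gauge-invariant
part of the Steinberg algebra is a union of finite-dimensional $C^*$-algebras, so
this map is injective on the fixed-point algebra, and hence injective.

Weights are additive under tensor products, so the formula
\[
  \mathsf d(xa,\mu-\nu,xb)=(\wt b-\wt a,\ \nu-\mu)
\]
defines a continuous cocycle $\cG(X^{I,L})\to\bP\times\bP$. On $Z(a,b)$, its value
is the bidegree of $f_a^*f_b$. We give the groupoid $C^*$-algebra the
$T\times T$-action dual to $\mathsf d$.

\begin{corollary}\label{cor:groupoid}
For $0\le q<1$, there is a $T\times T$-equivariant $*$-isomorphism
\[
  C(X^{I,L}_q)\cong C^*(\cG(X^{I,L})).
\]
The algebras $C(K_q)$ and $C(Y^I_q)$ are the higher-rank graph $C^*$-algebras of
\cite{MY}, and the continuous field $(C(X^{I,L}_q))_{0\le q<1}$ is trivial.
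\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:main} with the isomorphism just recalled and with
\cite[Theorem~1.6]{MY}. The field is trivial because $\Phi_q^{-1}$ turns its
generating sections $q\mapsto\Pi^q_{w_0}(a)$ into norm-continuous functions with
values in $C(X^{I,L}_0)$.
\end{proof}

An alternating bicharacter $\omega:\bP\times\bP\to\TT$ determines a multiparameter
quantum group $K_q^\omega$ \cite{LS}. Its $C^*$-algebra is the Rieffel deformation
of $C(K_q)$ for the action of $T\times T$ \cite{Wa}. That is, the product of
elements of bidegrees $(\mu',\mu)$ and $(\nu',\nu)$ is multiplied by
\[
  \tilde\omega\big((\mu',\mu),(\nu',\nu)\big)=\omega(\mu',\nu')\,\overline{\omega(\mu,\nu)}.
\]

\begin{corollary}\label{cor:twisted}
For $0<q<1$, the algebra $C(K_q^\omega)$ is isomorphic to the $C^*$-algebra of
$\cG(K)$ twisted by the $2$-cocycle
$(g,h)\mapsto\tilde\omega(\mathsf d(g),\mathsf d(h))$. In particular, it does not
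depend on $q$.
\end{corollary}

\begin{proof}
Equivariant isomorphisms pass to Rieffel deformations. For functions on $\cG(K)$
which are homogeneous for $\mathsf d$, the deformed product is the twisted
convolution. Both algebras are therefore the $C^*$-algebra of the same Fell bundle
over the amenable group $\bP\times\bP$.
\end{proof}

\section{The inclusion of a homogeneous space}
\label{sec:inclusion}

The unitaries of Theorem~\ref{thm:main} depend on $I$, and we now show that this is
unavoidable. The reason is that the coproduct sends certain generators to
elementary tensors at $q=0$, which it cannot do for $q>0$.

For $s\in\TT$, let $\varepsilon_s$ be the character of $\cT$ with $S^*\mapsto s$.
Then $\chi_s=\varepsilon_s\circ\pi^q$ is evaluation at the point $s$ of the maximal
torus of $\SU_q(2)$, and $\chi_1$ is the counit. Applying $\varepsilon_1$ to one leg
of $\pi^q_\bi$ therefore deletes the corresponding letter from $\bi$.

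\begin{lemma}\label{lem:grouplike}
Let $0<q<1$ and $x\in C(\SU_q(2))$. Suppose that $g(s)=\chi_s(x)$ never vanishes and
that $(\pi\boxtimes\pi)(x)=y'\otimes y''$ with $y',y''\in\cT$. Then $x$ is a scalar.
\end{lemma}

\begin{proof}
Rescale so that $g(1)=\varepsilon_1(y')=\varepsilon_1(y'')=1$. Applying
$\varepsilon_1$ to either leg gives $y'=y''=\pi(x)$. Applying
$\varepsilon_s\otimes\varepsilon_t$ gives $g(st)=g(s)g(t)$, and applying
$\varepsilon_s$ to one leg gives
\[
  (\chi_s\boxtimes\pi)(x)=g(s)\pi(x)=(\pi\boxtimes\chi_s)(x).
\]
Each of the families $(\chi_s\boxtimes\pi)_s$ and $(\pi\boxtimes\chi_s)_s$ is
jointly faithful. Hence left and right translation by $s$ both multiply $x$ by
$g(s)$. It follows that
\[
  (\chi_s\boxtimes\pi\boxtimes\pi\boxtimes\chi_t)(x)=g(s)g(t)\,\pi(x)\otimes\pi(x)
  =(\chi_s\boxtimes\pi)(x)\otimes(\pi\boxtimes\chi_t)(x),
\]
and so $\Delta(x)=x\otimes x$.

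The Haar state $h$ is faithful, so there is $y\in\cO(\SU_q(2))$ with $h(xy)\neq0$.
The map $(\id\otimes h(\,\cdot\,y))\Delta$ takes values in a finite-dimensional
subspace of $\cO(\SU_q(2))$, and it sends $x$ to $h(xy)x$. So $x$ is a
one-dimensional corepresentation of $\cO(\SU_q(2))$, and thus $x=1$.
\end{proof}

\begin{theorem}\label{thm:inclusion}
Let $0<q<1$, $I\subseteq\Simples$ and $L\le\bP_I$. There is a $*$-isomorphism
$\Phi:C(K_0)\to C(K_q)$ with $\Phi(C(X^{I,L}_0))=C(X_q^{I,L})$ if and only if $I$ is
a union of connected components of the Dynkin diagram.
\end{theorem}

\begin{proof}
If $I$ is such a union, then $K=K'\times K''$, where $I$ is the set of simple roots
of $K'$. For every parameter in $[0,1)$, the inclusion in question is
$C(K'_q)^{T_L}\otimes1\subseteq C(K'_q)\otimes C(K''_q)$. The tensor product of the
isomorphisms of Theorem~\ref{thm:main} for $K'$ and $K''$ is then as required.

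Now suppose that some $j\notin I$ lies in a component which meets $I$, and that
$\Phi$ exists. Take the word $\bi'\bi''$ for $w_0$, where $\bi'$ is reduced for
$w_0^I$ and $\bi''$ is reduced for the longest element of $W_I$. Certainly $j$
occurs in $\bi''$. It also occurs in $\bi'$. Indeed, with
$\lambda=\sum_{i\in I}\varpi_i$, the weight $\lambda-w_0^I\lambda=\lambda-w_0\lambda$
is dominant and is nonzero on the component of $j$, so it involves every simple root
of that component.

\emph{The isomorphism is a tensor product.} By Lemma~\ref{lem:extension}, both
$C(K_0)$ and $C(K_q)$ contain $\mathcal J=C(T,\cK(H_{w_0}))$ as an essential ideal.
So $\Phi(\mathcal J)\cap\mathcal J\neq0$, and for some $t\in T$ the irreducible
representation $x\mapsto\Phi(x)(t)$ does not vanish on $\mathcal J$. It is therefore
equivalent to evaluation at a point of $T$. After composing $\Phi$ with right
translations, which preserve the subalgebras, we may assume that
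\[
  \pi^q_{w_0}\circ\Phi=\Ad(U)\circ\pi^0_{w_0}
\]
for some unitary $U$ on $H_{\bi'}\otimes H_{\bi''}$. By \eqref{eq:parabolic} and
Lemma~\ref{lem:extension}, the images of $C(X_0^{I,L})$ and $C(X_q^{I,L})$ both
generate the von Neumann algebra $B(H_{\bi'})\otimes1$. So $U$ normalises this
factor, and hence $U=U'\otimes U''$.

\emph{An element with nonzero winding number.} Applying $\varepsilon_1$ to every
leg gives a surjection $C(K_0)\to C(T)$ which sends $f_{b_e(\mu)}$ to $\chi(\mu)$.
Its composition with $\Phi^{-1}$ factors through the abelianisation of $C(K_q)$,
which is $C(T)$ by Soibelman's classification \cite{So}. This produces a continuous
injection $T\to T$, which is a homeomorphism by invariance of domain. Thus there is
a homeomorphism $\gamma$ of $T$ such that
\[
  \Phi(f_{b_e(\mu)})|_T=\chi(\mu)\circ\gamma,\qquad\mu\in\bP^+.
\]
The loop $\alpha_j^\vee:\TT\to T$ is not null-homotopic. So we can choose $\mu$ such
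that $x=\Phi(f_{b_e(\mu)})$ has nonzero winding number along this loop.

\emph{The contradiction.} Since $\pi^0(u_{01})=0$, Equation~\eqref{eq:restriction}
gives
\[
  \pi^0_i(u_{b_e(\mu),b})=\delta_{b,b_e(\mu)}\,S^{*\langle\mu,\alpha_i^\vee\rangle}.
\]
Hence $\pi^0_{w_0}(f_{b_e(\mu)})$ is a tensor product of powers of $S^*$. As
$U=U'\otimes U''$, the operator $\pi^q_{w_0}(x)$ is a nonzero elementary tensor on
$H_{\bi'}\otimes H_{\bi''}$. By slicing, its two factors lie in the corresponding
tensor powers of $\cT$.

Apply $\varepsilon_1$ to all legs except one occurrence of $j$ in $\bi'$ and one in
$\bi''$. We find that the restriction of $x$ to $\SU_{q_j}(2)$ satisfies the
hypotheses of Lemma~\ref{lem:grouplike}. It is therefore a scalar, which contradicts
its nonzero winding number.
\end{proof}

For example, both $C(\SU_q(3))$ and its subalgebra $C(S^5_q)$ are isomorphic to
their crystal limits, but the inclusion $C(S^5_q)\subseteq C(\SU_q(3))$ is not.

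\end{document}
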